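\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tv}{\operatorname{TV}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rem}{\mathbf{r}}

\title{Global Solutions to the Full Euler System\\ with Data of Unbounded Variation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We construct global entropy solutions to the $3\times3$ Euler system of gas dynamics in one space dimension, for an initial pressure and velocity whose variation may be infinite on every interval. They need only be small in $L^\infty$ and in the scale invariant space $\dot W^{1/3,3}$, while the initial entropy has small variation. The solutions satisfy the Glimm--Lax regularization estimate. The exponent $1/3$ is sharp: below it, arbitrarily small isentropic data create an arbitrarily large entropy variation in an arbitrarily short time. The proof treats the gas as a chain of pipes coupled by controlled junctions.

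\medskip
\noindent\textit{2020 Mathematics Subject Classification:} 35L65, 35Q31, 76N10.
\end{abstract}

\section{Introduction}

Two classical theorems provide global solutions to systems of conservation laws in one space dimension. That of Glimm~\cite{Glimm} applies to $n\times n$ systems and requires a small total variation. That of Glimm and Lax~\cite{GL}, see also~\cite{BCM}, requires only a small oscillation and yields solutions whose variation per unit length is of order $1/t$, but it is confined to genuinely nonlinear $2\times2$ systems. Later works on rough data also deal with two equations~\cite{CFK,DiPerna83,Glass,HJ}, or with a special structure such as that of Temple systems~\cite{BGo}. Existence for larger systems outside $BV$ is a long standing problem, see~\cite[Section~8]{Survey} for an overview. The obstruction is the resonance among three wave families~\cite{JMR,MR}.

The basic physical example is the full Euler system, which in Lagrangian coordinates reads
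\begin{equation}\label{eq:E}
\partial_t v-\partial_x u=0,\qquad
\partial_t u+\partial_x p=0,\qquad
\partial_t\big(e+\tfrac12u^2\big)+\partial_x(pu)=0 .
\end{equation}
Large variations are allowed in~\cite{Liu,Temple} when the adiabatic exponent is close to $1$. The result closest to ours is due to Temple and Young~\cite{TY}, who obtain long time existence for data of small amplitude and large but finite variation. Periodic data with small variation per period are considered in~\cite{QX}, and special time periodic solutions in~\cite{TY2}. To our knowledge, all the general existence theorems for~\eqref{eq:E} with the ideal gas law need data of locally finite variation.

Here we remove this requirement on the pressure and on the velocity. Theorem~\ref{thm:main} gives a global solution, together with the Glimm--Lax estimate, when these two functions are small in $L^\infty\cap\dot W^{1/3,3}$. This covers $H^{1/2}$ data and compactly supported H\"older data of any exponent above $1/3$, provided the amplitude is small. The difficulty is a feedback that $2\times2$ systems do not have. A rough datum at once forms infinitely many shocks. They leave behind an uneven entropy, which never decays and which reflects all later waves. We show that the variation of this entropy is bounded by the cube of the $\dot W^{1/3,3}$ seminorm. Theorem~\ref{thm:sharp} shows that no such bound holds below the exponent $1/3$.

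The construction starts from an idea of Colombo, Guerra, Herty and Sachers~\cite{CGHS}. They couple pipes by a condition $\Psi=\Pi(t)$ on the traces and regard the control $\Pi$ as a part of the state. A change in $\Pi$ emits waves proportional to that change, and further effects are added by operator splitting. We view each contact discontinuity of~\eqref{eq:E} as a junction like their pumping station~\cite[Section~3.2.3]{CGHS}:
\begin{equation}\label{eq:J}
u(t,y+)-u(t,y-)=0,\qquad p(t,y+)-p(t,y-)=\Pi_y(t).
\end{equation}
During a time step, the controls are chosen so that sound waves pass through the junctions, and through each other, with unchanged strength. At the end of the step the controls are reset to zero. Sound waves thus behave as sticky particles, and junctions are their only source. This allows us to localize the decay of rarefactions at all scales at once, in an $\ell^3$ sense that matches the cubic entropy jump at a shock.

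Several other tools are borrowed. Interaction errors are stored in a standing front in~\cite{ABCD}. The spreading of rarefactions between approximate characteristics comes from~\cite{GL,BC}, and the weight we use for it goes back to~\cite{Lax}. That reflections at entropy jumps are the only quadratic interactions is exploited in~\cite{TY}. The relative energy method is due to Dafermos~\cite{Daf} and DiPerna~\cite{DiPerna79}.

Section~\ref{sec:CP} states the results. Section~\ref{sec:App} applies the existence theorem to specific data and deduces its sharpness. Section~\ref{sec:TD} contains the construction and the estimates.

\section{The Cauchy Problem with Rough Data}\label{sec:CP}

For the standard facts on Riemann problems and front tracking, see~\cite{Book}. In~\eqref{eq:E}, $v$ is the specific volume, $u$ the velocity, $e=e(v,s)$ the internal energy, $s$ the entropy and $p=-\partial_ve$ the pressure. A state is written $U=(p,u,s)$. We fix $\bar U=(\bar p,0,\bar s)$ and assume:
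\begin{description}
\item[(E)] Near $\bar U$, the function $e$ is smooth with positive definite Hessian, the temperature $\Theta=\partial_se$ is positive, and $\partial_v^2p>0$.
\end{description}
Every ideal polytropic gas satisfies~\textbf{(E)}. Let $c=\sqrt{-\partial_vp}$ be the sound speed, $\bar c=c(\bar U)$, and
\[
\ell(p,s)=\int_{\bar p}^p\frac{dp'}{c(p',s)},\qquad z_\pm=\frac{u\pm\ell}{2}.
\]
Then $(z_-,z_+,s)$ are coordinates near $\bar U$, and $\kappa=\partial_{z_+}c(\bar U)$ is positive.

\begin{definition}
An entropy solution to~\eqref{eq:E} with datum $U_o$ is a map $t\mapsto U(t)$, continuous in $L^1_{\rm loc}(\R)$ and with values near $\bar U$, such that $U(0)=U_o$ and both~\eqref{eq:E} and $\partial_ts\ge0$ hold in the sense of distributions.
\end{definition}

For $q>1$, the seminorm of $\dot W^{1/q,q}$ is given by
\[
[f]_q^q=\iint_{\R^2}\frac{|f(x)-f(y)|^q}{|x-y|^2}\,dx\,dy .
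\]
Like the total variation, it is invariant under dilations. The acoustic part of a datum $U_o$ is $f_o=(p_o-\bar p,u_o)$. We call $U_o$ \emph{regular} if it is smooth and $f_o$, $s_o'$ have compact support.

\begin{theorem}\label{thm:main}
Let~\textbf{(E)} hold. There are positive $\eps_o$ and $C$ such that, whenever
\[
\eps:=\|U_o-\bar U\|_{L^\infty}+\tv(s_o)+[f_o]_3\le\eps_o ,
\]
system~\eqref{eq:E} has an entropy solution with datum $U_o$ on $[0,+\infty[\times\R$. For all $t>0$ it satisfies:
\begin{enumerate}
\item $\|U(t)-\bar U\|_{L^\infty}\le C\eps$;
\item $\tv\big(s(t)-s_o\big)\le C\,[f_o]_3^3$;
\item $\tv\big((p,u)(t);I\big)\le C\big(|I|/t+[f_o]_3\big)$ for every interval $I$;
\item if $f_o\in L^2$, then $\|(p-\bar p,u)(t)\|_{L^\infty}\le C\,\|f_o\|_{L^2}^{2/3}\,t^{-1/3}$;
\item if $\tv(U_o)$ is finite, however large, then $\tv(U(t))\le C\big(\tv(U_o)+\eps\big)$;
\item if $U_o$ is regular, then
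\[
\|z_\pm(t)\|_{L^\infty}\le\|z_\pm(0)\|_{L^\infty}+C\big(\tv(s_o)+[f_o]_3^3\big),
\]
and $U(t)=U_o$ at distance greater than $2\bar ct$ from any interval that contains the supports of $f_o$ and $s_o'$.
\end{enumerate}
\end{theorem}

The proof occupies Section~\ref{sec:TD}. The initial density and temperature may be discontinuous. A jump in $p_o$ or $u_o$, however, makes $[f_o]_3$ infinite, so the theorem complements Glimm's and does not contain it. We do not address uniqueness for rough data.

The next result shows that the exponent cannot be lowered, either in the H\"older scale or in the scale invariant Sobolev one.

\begin{theorem}\label{thm:sharp}
Let~\textbf{(E)} hold. There are regular data $U_o^j$, with $s_o^j\equiv\bar s$ and $f_o^j$ supported in $[0,1]$, times $t_j\to0$ and entropy solutions $U^j$ on $[0,t_j]$ such that:
\begin{enumerate}
\item $f_o^j\to0$ in $C^{0,\alpha}$ for all $\alpha<1/3$, and $[f_o^j]_q\to0$ for all $q>3$;
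\item $U^j\to\bar U$ uniformly, but $\tv\big(s^j(t_j)\big)\to+\infty$;
\item each $U^j$ is a juxtaposition of non interacting Glimm solutions of small total variation.
\end{enumerate}
\end{theorem}

\section{Rough Sound Waves and Wave Trains}\label{sec:App}

\subsection{Sobolev and H\"older Data}

For $1<q<3$ we have $[f]_3^3\le(2\|f\|_{L^\infty})^{3-q}[f]_q^q$. Next, let $f$ be supported in $[0,1]$, bounded by $a$ and $\alpha$-H\"older with constant $H$. If $\alpha q>1$, then
\begin{equation}\label{eq:Holder}
[f]_q^q\le2\int_\R\frac{\min\{2a,H|h|^\alpha\}^q}{h^2}\,dh
=C_{\alpha,q}\,H^{1/\alpha}a^{q-1/\alpha}.
\end{equation}
In these classes, therefore, only the amplitude of $f_o$ has to be small.

\begin{proposition}
Fix $H>0$, $q\in\,]1,3[$ and $\alpha\in\,]1/3,1]$. Assume that either $[f_o]_q\le H$, or $f_o$ is supported in $[0,1]$ and $\|f_o\|_{C^{0,\alpha}}\le H$. Then Theorem~\ref{thm:main} applies as soon as $\|U_o-\bar U\|_{L^\infty}+\tv(s_o)$ is small enough, depending on $H,q,\alpha$.
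\end{proposition}

The case $q=2$ is that of $\dot H^{1/2}$. The H\"older case includes small multiples of almost every path of the Brownian bridge.

\subsection{Heating by a Wave Train}

Fix a small $\beta>0$ and a smooth $\chi$, supported in $]0,1[$ and equal to $1$ on $[1/4,3/4]$. For small $a>0$ consider the datum
\[
z_+=\beta a\,\chi(x)\sin(x/a),\qquad z_-=0,\qquad s=\bar s .
\]
By~\eqref{eq:Holder} with $\alpha=1$, we have $[f_o]_3^3\le Ca^2$. Theorem~\ref{thm:main} gives a solution $U^a$ with
\begin{equation}\label{eq:train}
|z_+|\le Ca,\qquad|z_-|+|s-\bar s|\le Ca^2,\qquad\tv(U^a(t))\le C\beta .
\end{equation}
For a strictly hyperbolic system with genuinely nonlinear or linearly degenerate fields and a strictly convex entropy, an entropy solution that stays in the small variation domain of the standard semigroup is a trajectory of it~\cite{BGu}. Hence $U^a$ is the Glimm solution.

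\begin{lemma}\label{lem:heat}
Let $T_*=2/(\kappa\beta)$. There is $c_*>0$ such that $\|s^a(T_*)-\bar s\|_{L^\infty}\ge c_*a^2$ for all small $a$.
\end{lemma}

\begin{proof}
We use a weakly nonlinear limit, in the spirit of~\cite{DM}. If the claim fails, then along a sequence $a\to0$ the measure $\partial_ts^a$ has mass $o(a^2)$ in $[0,T_*]\times\R$. Fix a large $L$ and consider the bands $|x-x_a-\bar ct|<La$, with $x_a\in2\pi a\mathbb Z\cap[1/3,2/3]$. A number of order $1/a$ of them are disjoint. So, in one of them, $\partial_ts^a$ has mass $o(a^3)$ and the time integral of the variation of $U^a(t)$ is $O(a)$. The functions
\[
w^a(t,y)=a^{-1}z_+(t,x_a+\bar ct+ay),\qquad|y|<L,
\]
are bounded in $L^\infty$ and in $L^1_tBV_y$, and $w^a(0,y)=\beta\sin y$.

Multiply~\eqref{eq:E} by the left eigenvector at $\bar U$ for the speed $\bar c$. After a normalization, this gives $\partial_tA_1+\partial_xQ_1=0$, where $A_1=z_++O(|U-\bar U|^2)$ and $Q_1-\bar cA_1=O(|U-\bar U|^2)$. We also have $\partial_tA_2+\partial_xQ_2=-\bar\Theta\,\partial_ts$, with
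\[
A_2=\tfrac12u^2+e-\bar e+\bar p(v-\bar v)-\bar\Theta(s-\bar s),\qquad Q_2=(p-\bar p)u .
\]
The quadratic parts of $A_2$ and $Q_2$ are $z_+^2+z_-^2+\text{const}\,(s-\bar s)^2$ and $\bar c(z_+^2-z_-^2)$. On the curve $z_-=0$, $s=\bar s$, one has $dQ_i=c\,dA_i$. Hence, by~\eqref{eq:train},
\[
Q_1-\bar cA_1=\tfrac12\kappa z_+^2+O(a^3),\qquad
Q_2-\bar cA_2=\tfrac23\kappa z_+^3+O(a^4).
\]
The first balance and the $BV$ bound make $w^a$ compact in $L^1$. A limit $w$ is a $BV$ function that solves
\[
\partial_tw+\partial_y(\tfrac12\kappa w^2)=0,\qquad
\partial_t(w^2)+\partial_y(\tfrac23\kappa w^3)=0 .
\]
Both $w$ and $w^2$ take their initial values weakly, so $w$ takes the value $\beta\sin y$ strongly. The two Rankine--Hugoniot conditions exclude jumps, and the chain rule gives all entropy equalities. If $L$ is large, Kruzhkov's theorem~\cite{K} shows that $w$ coincides for $|y|<2\pi$ with the entropy solution with datum $\beta\sin y$. The latter has a shock at $y=\pi$ for $t>T_*/2$, a contradiction.
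\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Take $n=\lceil a^{-2}|\log a|\rceil$ copies of $U^a$, translated by multiples of $D=1+4\bar cT_*$. They do not interact before time $T_*$. Divide $t$ and $x$ by $nD$. The new datum is supported in $[0,1]$, with amplitude $O(a)$ and Lipschitz constant $O(n)$. Its $C^{0,\alpha}$ norm is $O(a^{1-\alpha}n^\alpha)$ and, by~\eqref{eq:Holder}, $[f_o]_q^q=O(na^{q-1})$. Both vanish as $a\to0$ when $\alpha<1/3$ and $q>3$. By Lemma~\ref{lem:heat}, at time $T_*/(nD)$ the variation of $s$ is at least $c_*na^2\ge c_*|\log a|$.
\end{proof}

\section{Technical Details}\label{sec:TD}

Constants denoted by $C$ depend only on $e$ and $\bar U$. Until the last step of the proof, $U_o$ is a regular datum with $\eps$ small.

\subsection{Comparison with Smooth Flows}

Use the maximum norm on $\R^2$. Given $\Lambda>0$, call $\hat f\in C_c^\infty(\R;\R^2)$ \emph{admissible} if $\|\hat f\|_{L^\infty}\le\|f_o\|_{L^\infty}$ and $\|\hat f'\|_{L^\infty}\le\Lambda$. Set
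\[
\delta(\Lambda)^3=\Lambda\,\inf\big\{\|f_o-\hat f\|_{L^2}^2:\hat f\text{ admissible}\big\}.
\]

\begin{lemma}\label{lem:approx}
For all $\Lambda>0$, $\ \sum_{k\in\mathbb Z}\delta(2^k\Lambda)^3\le C[f_o]_3^3$.
\end{lemma}

\begin{proof}
We apply a Calder\'on--Zygmund stopping time argument to each component $f$ of $f_o$. For a dyadic interval $I$, let $f_I$ be the mean of $f$ on $I$ and
\[
a(I)^3=|I|^{-2}\iint_{3I\times3I}|f(x)-f(y)|^3\,dx\,dy .
\]
Then $\sum_Ia(I)^3\le C[f]_3^3$. Let $\mathcal I_\Lambda$ be the family of maximal dyadic intervals with $a(I)>\Lambda|I|$. They lie in a bounded set and, by maximality, satisfy $a(I)\le C\Lambda|I|$. Put $g=f_I$ and $r=|I|$ on each $I\in\mathcal I_\Lambda$, and $g=f$, $r=0$ elsewhere.

Every dyadic $J\ni x$ with $|J|\ge r(x)$ has $a(J)\le C\Lambda|J|$. By telescoping, $|g(x)-f_J|\le C\Lambda|J|$. Comparing two equal or adjacent such intervals, we get
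\[
|g(x)-g(y)|\le C_0\Lambda\big(|x-y|+r(x)+r(y)\big).
\]
The function $\hat f(x)=\inf_y\{g(y)+C_0\Lambda(r(y)+|x-y|)\}$ is thus $C_0\Lambda$-Lipschitz, and $|\hat f-g|\le C_0\Lambda r$. Therefore
\[
\Lambda\|f-\hat f\|_{L^2}^2\le C\sum_{I\in\mathcal I_\Lambda}(\Lambda|I|)^3 .
\]
Truncation and mollification make $\hat f$ admissible for $C_0\Lambda$. Now replace $\Lambda$ by $2^k\Lambda/C_0$ and sum over $k$. Each $I$ contributes a geometric series bounded by $Ca(I)^3$.
\end{proof}

\begin{lemma}\label{lem:smooth}
There is $c_o>0$ such that, if $\hat f$ is admissible for $\Lambda$, the datum with acoustic part $\hat f$ and entropy $s_o$ has a smooth solution $\hat U$ on $[0,c_o/\Lambda]$, with
\[
|\hat U-\bar U|\le C\eps,\qquad|\partial_x\hat p|+|\partial_x\hat u|\le C\Lambda .
\]
Let $t\le c_o/\Lambda$. Let $U$ be a $BV$ function on $[0,t]\times\R$, close to $\bar U$ and equal to $\hat U$ for large $|x|$, that satisfies~\eqref{eq:E} and $\partial_ts\ge0$ up to measures of total mass $\mu$. Then
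\begin{equation}\label{eq:rel}
\|U(t)-\hat U(t)\|_{L^2}^2\le C\big(\|U(0)-\hat U(0)\|_{L^2}^2+\mu\big).
\end{equation}
\end{lemma}

\begin{proof}
A smooth solution has $s=s_o$ and
$(\partial_x\pm c^{-1}\partial_t)z_\pm=\pm\frac12\,\partial_s\ell\;s_o'$.
Integration along characteristics gives $|z_\pm|\le C\eps$. Differentiate in $t$ and integrate again. The supremum $N$ of $|\partial_tz_\pm|$ on $[0,t]\times\R$ satisfies $N\le C\Lambda+CtN^2+C\eps N$. Hence $N\le C\Lambda$ for $t\le c_o/\Lambda$, and the solution persists up to that time. The bounds on $\partial_x\hat p=-\partial_t\hat u$ and $\partial_x\hat u=\partial_t\hat v$ follow.

By~\textbf{(E)}, the quantity
$A=\frac12(u-\hat u)^2+e-\hat e+\hat p(v-\hat v)-\hat\Theta(s-\hat s)$
is comparable to $|U-\hat U|^2$. Up to a measure of mass $C\mu$,
\[
\partial_tA+\partial_x\big((p-\hat p)(u-\hat u)\big)\le
-\partial_x\hat u\,\big(p-\hat p-\hat p_v(v-\hat v)-\hat p_s(s-\hat s)\big)\le C\Lambda A ,
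\]
where $\hat p_v,\hat p_s$ are the derivatives of $p(v,s)$ at $\hat U$. Note that $s_o'$ does not appear. Gronwall's lemma gives~\eqref{eq:rel}.
\end{proof}

\subsection{The Gas as a Chain of Pipes}

\subsubsection{Fronts and Junctions}

The acoustic families, of speeds $\pm c$, are labelled $\pm$. The \emph{strength} $\sigma$ of an acoustic wave is the jump of $u$ across it. It is positive for rarefactions and negative for shocks. Shock and rarefaction curves have a second order contact. So, in the coordinates $(z_-,z_+,s)$, the state to the right of a wave with left state $U$ is
\begin{equation}\label{eq:W}
W_\sigma^\pm(U)=U+\sigma\,\mathbf e_\pm+\min\{\sigma,0\}^3\,\Gamma^\pm(U,\sigma),
\end{equation}
where $\mathbf e_\pm$ is the unit vector of the $z_\pm$ axis and $\Gamma^\pm$ is smooth.

A \emph{front} is a moving jump from $U$ to $W^\pm_\sigma(U)$. Fronts of strength zero are kept and treated as shocks. A \emph{junction} is a standing jump at a point $y$ that satisfies~\eqref{eq:J} for some $\Pi_y$. Denote by $j_y$ and $\varsigma_y$ the jumps of $U$ and of $s$ at $y$. Then $|j_y|$ is comparable to $|\varsigma_y|+|\Pi_y|$.

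\begin{lemma}\label{lem:int}
The following operations can be performed without changing the outer states.
\begin{enumerate}
\item A front crosses a junction and keeps its strength $\sigma$. Then $j_y$ changes by at most $C|\sigma|^3|j_y|$, and $\Pi_y$ by at most $C|\sigma||j_y|$.
\item Two fronts of opposite families cross and keep their strengths $\alpha,\beta$. They leave a new junction with $|j_y|\le C(|\alpha|^3|\beta|+|\alpha||\beta|^3)$.
\item Two fronts of the same family merge into one of strength $\alpha+\beta$. They leave a new junction with $|j_y|\le C|\alpha\beta|(|\alpha|+|\beta|)$.
\item The control $\Pi_y$ is reset to $0$. The junction emits two waves of strengths $\alpha$ and $-\alpha$, with $|\alpha|\le C|\Pi_y|$, and $\varsigma_y$ changes by at most $C|\alpha|^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
In 1--3 the sum of the strengths is preserved, so $u$ is continuous at the resulting standing jump. In~1, both traces are moved by the same map, $W_\sigma^-$ or $(W_\sigma^+)^{-1}$. This map displaces points by $O(|\sigma|)$ and has differential $\mathrm{Id}+O(|\sigma|^3)$.

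In~2 and~3 the new jump is comparable to $W^+_\alpha W^-_\beta U-W^-_\beta W^+_\alpha U$, respectively to $W^\pm_\beta W^\pm_\alpha U-W^\pm_{\alpha+\beta}U$. The translations in~\eqref{eq:W} cancel. The last term in~\eqref{eq:W} and its $U$ derivative are $O(|\sigma|^3)$, and its $\sigma$ derivative is $O(\sigma^2)$. Both bounds follow.

In~4 we take the Lax solution of the Riemann problem. It depends in a Lipschitz way on the data, and reduces to a contact discontinuity if $\Pi_y=0$; compare~\cite[Section~4.1.1]{CGHS}. The bound on $\varsigma_y$ follows from~\eqref{eq:W}.
\end{proof}

\subsubsection{The Splitting Algorithm}

Divide the time axis into consecutive \emph{windows} of lengths $T_k=2^kT_0$, $k\ge0$. Window $k$ ends before time $2T_k$. Set
\[
\lambda_k=\frac1{\kappa T_k},\qquad\delta_k=\delta\Big(\frac{c_o}{2T_k}\Big),\qquad
\omega_k=\sum_{j=0}^k2^{j-k}\delta_j .
\]
Lemma~\ref{lem:approx} and Young's inequality give, whatever $T_0$ is,
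\begin{equation}\label{eq:omega}
\sum_k\omega_k^3\le C[f_o]_3^3 .
\end{equation}
We take $T_0\|f_o'\|_{L^\infty}$ small and work on a fixed finite number of windows. They are divided into time steps $\Delta_n$ of length $\nu$, with $T_0/\nu$ an integer. The symbol $o(1)$ denotes a bound that vanishes as $\nu\to0$. It may depend on the datum and on the fixed parameters, but it is uniform in everything else.

To \emph{resolve} a jump at $y$ means to replace it with the profile of its Riemann solution. Rarefactions are split into fronts of strength at most $\nu$. The contact stays at $y$ as a junction. The fronts are put at distinct points within distance $\nu^2$ of $y$, in a neighborhood free of other jumps. At time $0$, we sample $U_o$ on a grid of mesh $\nu$ and resolve all jumps. Three kinds of \emph{events} follow.

\smallskip\noindent\emph{Collisions.} During a step, a shock moves with its Rankine--Hugoniot speed, up to an error $\nu$. A rarefaction front moves with a speed strictly between the characteristic speeds on its two sides. After each event, the speeds are chosen so that the next collision is a single binary one and does not occur at the end of a step. Collisions are treated by 1--3 in Lemma~\ref{lem:int}. Adjacent rarefactions of one family diverge, so positive strengths stay at most $\nu$. The number of fronts does not increase and two discontinuities meet at most once. Hence a step contains finitely many collisions.

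\smallskip\noindent\emph{Resets.} At the end of each step, all junctions with $\Pi_y\ne0$ are resolved.

\smallskip\noindent\emph{Regroupings.} After the last reset of a window, divide the $+$ fronts, from left to right, into maximal \emph{blocks} of consecutive fronts. A block is either a single front, or has both diameter and total absolute strength at most $\sqrt\nu$. In each block, slide the first front to the right, using 1--3 in Lemma~\ref{lem:int}, until it has merged with all the others. New junctions are placed slightly off the fronts. If the result is a rarefaction, split it into very close fronts of strength at most $\nu$. Then do the same for the $-$ fronts, sliding to the left.

\subsubsection{First Estimates}

The following notation refers to one window, whose index we often omit. For a horizontal or vertical segment $I$ in the $(t,x)$ plane, $m_\pm(I)$ is the total absolute strength of the $\pm$ fronts that meet $I$, and $m=m_++m_-$. On a vertical segment, fronts are counted on arrival. For a measure $\mu$ on a line and $a>0$, define the \emph{excess}
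\[
E_a(\mu)=\sup\Big(\sum_i\big(\mu(I_i)-a\lambda|I_i|\big)_+^3\Big)^{1/3},
\]
the supremum being over finite families of disjoint intervals, points included. Let $\rho_\pm(I)$ be the total strength of the $\pm$ rarefactions in $I$ at the beginning of the window, and
\[
P=\max\{E_4(\rho_+),E_4(\rho_-)\}.
\]

A \emph{root} is a front present at the beginning of the window or emitted during it. Followed through the mergers, it describes a polygonal line. The roots that have merged into a given front form, with their lines, a \emph{tree}. The \emph{mass} of a set of roots is the sum of their absolute strengths. Suppose that each root line of a tree crosses a given curve at most once. Then the fronts of that tree which cross the curve have total absolute strength at most the mass of the tree.

Assume the solution is constructed up to a time $\bar t$. Let $Y$ be the $\ell^3$ norm of the masses of all trees, at the end of the window or at $\bar t$ if this is earlier. Let $d_y=\sup_{t\le\bar t}|j_y(t)|$. We use a small constant $\theta$, depending only on $e$ and $\bar U$, and the a priori assumption
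\begin{description}
\item[(H)] Up to time $\bar t$, one has $|U-\bar U|\le\theta$ and $\sum_yd_y\le\theta$, and $P,Y\le\theta$ in each window.
\end{description}
It is in force until Section~\ref{sec:end}. The constants $C$ do not depend on $\theta$.

The controls vanish after a reset. By Lemma~\ref{lem:int},
\begin{equation}\label{eq:Pi}
\sup_{\Delta_n}|\Pi_y|\le Cd_y\,m(\Delta_n\times\{y\})+b_{y,n}.
\end{equation}
Here $b_{y,n}$ is the sum of two terms. The first is $C$ times the initial size of $j_y$, and occurs if the junction was created in $\Delta_n$ or in the regrouping just before it. The second is $C\sqrt\nu\,d_y$, and occurs if $\Delta_n$ follows a regrouping. For small $\nu$, $\sum_{y,n}b_{y,n}\le C\sum_yd_y$.

Let $M_*$ be the total absolute strength of all the fronts born at time $0$ or at a reset, in any window. Each family moves in one direction only. So the strength that ever crosses a vertical line is at most $M_*$, and~\eqref{eq:Pi} gives $M_*\le C\tv(f_o)+C\theta M_*+C\sum_yd_y$. Thus
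\begin{equation}\label{eq:Mstar}
M_*\le C\Big(\tv(f_o)+\sum_yd_y\Big).
\end{equation}
Apart from item~5 of the theorem, this bound is used only for compactness and for $o(1)$ terms.

By~\eqref{eq:Mstar}, a regrouping has $O(\nu^{-1/2})$ blocks. Each point is swept by at most one front per family, of strength at most $\sqrt\nu$. By Lemma~\ref{lem:int}, a regrouping therefore changes $U$ by $o(1)$ in $L^\infty\cap L^1$, and changes the sequence $(j_y)_y$, new junctions included, by $o(1)$ in $\ell^1$.

The error in the Rankine--Hugoniot conditions is at most $C\nu|\sigma|$ at a front and $C|\Pi_y|$ at a junction. By~\eqref{eq:Pi}, the time integral of $\sum_y|\Pi_y|$ is $O(\nu)$, and the resets change $U$ by $O(\nu^2)$ in $L^1$ altogether. Across fronts, $s$ does not decrease in time. Hence $U$ satisfies~\eqref{eq:E} and $\partial_ts\ge0$ up to measures of mass $o(1)$. Lemma~\ref{lem:smooth} then provides, in each window, a smooth $\hat U$ with
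\begin{equation}\label{eq:L2}
|\partial_x\hat p|+|\partial_x\hat u|\le C\lambda,\qquad
\lambda\|U(t)-\hat U(t)\|_{L^2}^2\le C\delta^3+o(1).
\end{equation}

\subsection{Estimates in One Window}

Shift time so that the window is $[0,T]$, with the solution defined on $[0,\bar t]$ and $\bar t\le T$. The value at $T$ is the one before the regrouping. We write the estimates for the $+$ family. Those for the $-$ family follow by the symmetry $(x,u)\mapsto(-x,-u)$.

\begin{lemma}\label{lem:cubic}
The initial jumps of the junctions created in the window have total size at most $CY^3$. The same bound holds for the sum over $y$ of the variations in time of $\varsigma_y$.
\end{lemma}

\begin{proof}
When trees of masses $M_1$ and $M_2$ merge, the sum of the cubes of the masses grows by $3M_1M_2(M_1+M_2)$. So mergers contribute at most $CY^3$.

At time $0$, the signed strengths in an interval $I$ add up to an increment of $u$. Hence $m(I)\le2\rho_+(I)+2\rho_-(I)+C\theta\le C(\lambda|I|+1)$. By~\eqref{eq:Pi}, the total mass $M'$ emitted in the window satisfies $M'\le C\theta(1+M')$. It follows that the roots whose lines can meet a given tree have mass at most $C$. Along one $-$ root line, the fronts of a $+$ tree of mass $M$ satisfy $\sum|\alpha|^3\le M^3$. Bounding each $|\beta|$ by the mass of its roots, we obtain $\sum|\alpha|^3|\beta|\le CY^3$, the sum being over all crossings. The symmetric sum is treated in the same way.

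The fronts that cross the junction $y$ change $\varsigma_y$ by at most $Cd_yY^3$ in all. At a reset, one of the two emitted waves is a shock, hence a single root of mass $|\alpha|$. So resets contribute at most $CY^3$.
\end{proof}

Let $Z$ be the supremum of $E_{\theta^{-1/2}}(m)$ over all horizontal and vertical lines in $[0,\bar t]\times\R$. It is at most $M_*$. Set
\[
R=\theta(Y+Z).
\]
We write $\rem_i(A)$ for any finite sequence of the form $r_i+o(1)$, with $r_i\ge0$ and $\|r\|_{\ell^3}\le CA+o(1)$. We shall often use the following rule:
\begin{equation}\label{eq:rule}
0\le a_i\le\rem_i(A),\quad\sum_ia_i\le CM_*
\qquad\Longrightarrow\qquad\|a\|_{\ell^3}\le CA+o(1).
\end{equation}
Indeed, the sequence $(a_i-r_i)_+$ is $o(1)$ in $\ell^\infty$ and bounded in $\ell^1$.

Since $Y^3\le\theta Y$, Lemma~\ref{lem:cubic}, \eqref{eq:rule} and~\eqref{eq:Pi} give, with $n$ running over the steps of the window,
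\begin{equation}\label{eq:small}
\begin{gathered}
\sum_{y,n}b_{y,n}\le CR+o(1),\qquad
\Big(\sum_nm(\Delta_n\times\{y\})^3\Big)^{1/3}\le CZ+o(1),\\
\sum_y|\Pi_y(t)|\le CR+o(1).
\end{gathered}
\end{equation}

\subsubsection{Paths and Strips}

\begin{lemma}\label{lem:path}
Let $t^*\le\bar t$ and let $(t^*,x^*)$ lie on no $+$ front. There is a polygonal \emph{path} $\xi\colon[0,t^*]\to\R$ that ends at $x^*$, meets no $+$ front and satisfies $|\dot\xi-c(U(t,\xi))|\le C\nu$ a.e. Two paths do not cross.
\end{lemma}

\begin{proof}
Between consecutive events, the discontinuities bound cells where $U$ is constant. In a cell, let $a_l$ be the speed of the left side if this is a $+$ front, and $a_l=+\infty$ otherwise. Let $a_r$ be the speed of the right side if this is a $+$ front, and $a_r=-\infty$ otherwise. By the Lax inequalities and the bound on the rarefaction fronts, $a_r-C\nu\le c\le a_l+C\nu$.

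If $a_r\le a_l$, fill the cell with parallel segments, whose speed is the point of $[a_r,a_l]$ nearest to $c$. Backward in time, they do not approach a $+$ side. If $a_l<a_r$, use the segments that divide the cell in a constant ratio. They do not touch the sides, because two $+$ fronts are apart just after any event.

Follow these segments backward, passing to the cell on the left at each junction or $-$ front. A collision point from which a $+$ front leaves could only be reached through a cell adjacent to that front, so it is avoided. The rule determines the path uniquely, hence paths do not cross.
\end{proof}

A \emph{strip} $S$ is the open region between two paths on $[0,t^*]$, and $S(t)$ is its section at time $t$. Each $+$ tree at time $t^*$ lies either inside or outside $S$. We associate with $S$:
\begin{itemize}
\item the scaled width $h(t)=\lambda|S(t)|$, with minimum $h_*$ and maximum $H$;
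\item the sum $w$ of the signed strengths of the $+$ fronts in $S(t^*)$;
\item the mass $M$ of all its $+$ roots, and the mass $g$ of those emitted at resets;
\item the quantity $G=g+\frac\theta T\int_0^{t^*}m(S(t))\,dt$.
\end{itemize}
Note that $G$ is additive when a strip is subdivided by paths.

\begin{lemma}\label{lem:width}
For all $t,t'\in[0,t^*]$,
\begin{equation}\label{eq:width}
\Big|h(t)-h(t')-w\,\frac{t-t'}T\Big|\le C\theta(h_*+|w|)+C(G+\nu).
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi=\sqrt{\bar c/c}$ and $\tilde h(t)=\lambda\int_{S(t)}\phi\,dx$, so that $|\tilde h-h|\le C\theta H$. Denote jumps by $\Delta$. Between events,
\[
\frac{d\tilde h}{dt}=\lambda\sum\big(\Delta(c\phi)-\dot x\,\Delta\phi\big)+O(\lambda\nu),
\]
the sum being over the discontinuities in $S(t)$. Each term equals $\big(\frac12+\frac{\dot x}{2\bar c}+O(\theta)\big)\Delta c$. This is $\kappa\sigma+O(\theta|\sigma|)$ at a $+$ front, $O(\theta|\sigma|)$ at a $-$ front and $O(d_y)$ at a junction.

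The signed sum of the $+$ strengths in $S(t)$ differs from $w$ by at most $g$. A junction stays in $S$ for a time at most $CH/\lambda$. The resets change $\tilde h$ by less than $\nu$ in all, if $\nu$ is small. As $\lambda\kappa=1/T$, the left hand side of~\eqref{eq:width} is at most $C(\theta H+G+\nu)$. In particular, for small $\theta$,
\begin{equation}\label{eq:H}
H\le C(h_*+|w|+G+\nu),
\end{equation}
and~\eqref{eq:width} follows.
\end{proof}

\begin{lemma}\label{lem:source}
For any finite family of disjoint strips $S_i$ on $[0,t^*]$,
\begin{align}
G_i&\le C\sqrt\theta\,(h_{*,i}+|w_i|)+\rem_i(R),\label{eq:G}\\
M_i&\le C(h_{*,i}+|w_i|)+\rem_i(P+R).\label{eq:M}
\end{align}
\end{lemma}

\begin{proof}
The mass emitted by the junction $y$ at the end $t_n$ of $\Delta_n$ is at most $C$ times the right hand side of~\eqref{eq:Pi}. Split the mass of each emitted front into two parts, proportional to the two terms there. By~\eqref{eq:small}, the second parts contribute $\rem_i(R)$ to $g_i$.

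For the first parts, fix $y$. Let $n_i\le n_i'$ be the first and the last step at which $y$ emits a $+$ front into $S_i$. One emission may be shared among several strips, but the shares add up to at most $Cd_y\,m(\Delta_n\times\{y\})$. By~\eqref{eq:small}, the contributions of the steps $n_i$ and $n_i'$ have $\ell^3$ norm at most $Cd_y(Z+o(1))$.

Let now $n_i<n<n_i'$. Fronts are born within $\nu^2$ of $y$, while a path advances by at least $\bar c\nu/2$ in a step. Hence $(t_n,y)\in S_i$. The intervals $J_i=\bigcup_{n_i<n<n_i'}\Delta_n$ are therefore disjoint, and $\lambda|J_i|\le CH_i+o(1)$. By the definition of $Z$, these steps contribute at most $Cd_y\big(\theta^{-1/2}H_i+\rem_i(Z)\big)$. Summing over $y$ with Minkowski's inequality and~\textbf{(H)},
\[
g_i\le C\sqrt\theta\,H_i+\rem_i(R).
\]
At each time the sections $S_i(t)$ are disjoint. So the same bound holds for the integral term in $G_i$, again by the definition of $Z$ and Minkowski's inequality. Now~\eqref{eq:G} follows from~\eqref{eq:H}.

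The signed $+$ strengths in $S(0)$ add up to at least $w-g$. Therefore $M\le2\rho_+(S(0))+|w|+2g$. Finally $\rho_+(S_i(0))\le4h_i(0)+\rem_i(P)$, so that~\eqref{eq:H} and~\eqref{eq:G} give~\eqref{eq:M}.
\end{proof}

\subsubsection{Concentration of Waves}

By~\eqref{eq:M}, the absolute strength in an interval is controlled by the signed one. The latter depends essentially on the values of $U$ at the two ends, which~\eqref{eq:L2} controls on average.

\begin{lemma}\label{lem:hor}
There is a constant $K$, independent of $\theta$, such that on every horizontal line in $[0,\bar t]\times\R$
\[
E_K(m_+)\le C(\delta+P+R)+o(1).
\]
\end{lemma}

\begin{proof}
Fix the time $t^*$. Let $\zeta=\frac12(u+p/\bar c)$ and $\psi=\zeta(U)-\zeta(\hat U)$. The jump of $\zeta$ is $\sigma+O(\theta|\sigma|)$ at a $+$ front, $O(\theta|\sigma|)$ at a $-$ front and $\Pi_y/(2\bar c)$ at a junction. By~\eqref{eq:L2}, a strip with final section $I=\,]a,b[$ satisfies
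\[
|w|\le|\psi(a)|+|\psi(b)|+C\lambda|I|+C\theta\,m(I)+C\sum_{y\in I}|\Pi_y| .
\]
Use~\eqref{eq:M}, \eqref{eq:small} and the definition of $Z$. For disjoint intervals whose ends are not points of jump, we obtain
\begin{equation}\label{eq:hor}
m_+(]a_i,b_i[)\le C_1\big(\lambda(b_i-a_i)+|\psi(a_i)|+|\psi(b_i)|\big)+\rem_i(P+R),
\end{equation}
with $C_1\ge1$ independent of $\theta$. Set $K=4C_1$.

Let $I_i$ be disjoint intervals with $m_+(I_i)>K\lambda|I_i|$. The measure $m_+$ is finite. So repeated dilation yields intervals $J_i\supseteq I_i$, of positive length, with
\[
m_+(J_i)>K\lambda|J_i|,\qquad m_+(9J_i)\le9K\lambda|J_i| .
\]
By Vitali's lemma, there is a subfamily $\mathcal J$ such that the intervals $3J$, $J\in\mathcal J$, are disjoint and each $J_i$ lies in some $9J$. With $x_J=\lambda|J|$, we get
\[
\sum_im_+(I_i)^3\le\sum_{J\in\mathcal J}m_+(9J)^3\le C\sum_{J\in\mathcal J}x_J^3,
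\qquad\sum_{J\in\mathcal J}x_J\le M_* .
\]
Put $q_J^3=\lambda\int_{3J}\psi^2\,dx$. In each outer third of $3J$, choose a point of continuity where $\psi^2\le q_J^3/x_J$. Then~\eqref{eq:hor} gives
\[
4C_1x_J\le3C_1x_J+2C_1\,q_J^{3/2}x_J^{-1/2}+\rem_J(P+R).
\]
Considering the cases $x_J\le q_J$ and $x_J>q_J$, we deduce $x_J\le2q_J+\rem_J(P+R)$. By~\eqref{eq:L2}, $\|q\|_{\ell^3}\le C\delta+o(1)$. We conclude by~\eqref{eq:rule}.
\end{proof}

\begin{proposition}\label{prop:window}
If $\theta$ is small enough, then
\begin{equation}\label{eq:YZ}
Y+Z\le C(\delta+P)+o(1).
\end{equation}
If $\bar t=T$, the value $P'$ of $P$ in the next window satisfies
\begin{equation}\label{eq:P}
P'\le\tfrac12(\delta+P)+o(1).
\end{equation}
\end{proposition}

\begin{proof}
Let $B=\delta+P+R$.

\smallskip\noindent\textbf{1. Trees.} Enclose each $+$ front at time $\bar t$ in a strip with $h(\bar t)\le\nu$ that contains no other $+$ front at that time. By Lemma~\ref{lem:hor} applied to points, the strengths of these fronts have $\ell^3$ norm at most $CB+o(1)$. Then~\eqref{eq:M} and~\eqref{eq:rule} give $Y\le CB+o(1)$.

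\smallskip\noindent\textbf{2. Strips.} We claim that disjoint strips on $[0,\bar t]$ satisfy
\begin{equation}\label{eq:narrow}
M_i\le Ch_{*,i}+\rem_i(B).
\end{equation}
By~\eqref{eq:width} and~\eqref{eq:G}, the quantity $h_{*,i}+C\sqrt\theta(h_{*,i}+|w_i|)+\rem_i(R)$ bounds $h_i(0)$ if $w_i\ge0$, and bounds $h_i(\bar t)$ if $w_i<0$. In the first case we use $w_i\le4h_i(0)+g_i+\rem_i(P)$. In the second we use $|w_i|\le Kh_i(\bar t)+\rem_i(B)$, from Lemma~\ref{lem:hor}. For small $\theta$, both give $|w_i|\le Ch_{*,i}+\rem_i(B)$. The claim follows from~\eqref{eq:M}.

\smallskip\noindent\textbf{3. Vertical lines.} Let $J_i$ be disjoint segments of a vertical line. Choose one path ending between each pair of consecutive $+$ fronts at time $\bar t$. Among the $+$ trees that meet $J_i$, set apart the leftmost and the rightmost. The contributions of one tree to the different $m_+(J_i)$ add up to at most its mass. So the extreme trees contribute a sequence of $\ell^3$ norm at most $2Y$.

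The remaining trees lie in a strip $S_i$ whose sides are chosen paths running between the two extreme trees. Both sides then cross $J_i$. Hence the strips $S_i$ are disjoint and $h_{*,i}\le C\lambda|J_i|$. By~\eqref{eq:narrow} and step~1,
\[
m_+(J_i)\le C_2\lambda|J_i|+\rem_i(B).
\]
Take $\theta^{-1/2}\ge2\max\{C_2,K\}$. With Lemma~\ref{lem:hor} and~\eqref{eq:rule}, we get $Y+Z\le CB+o(1)$. For small $\theta$ the term $CR=C\theta(Y+Z)$ is absorbed, which proves~\eqref{eq:YZ}. In particular $R\le C\theta(\delta+P)+o(1)$.

\smallskip\noindent\textbf{4. Regrouping.} Let $\bar t=T$. By~\eqref{eq:width} and $h(0)\ge0$, every strip on $[0,T]$ satisfies
\begin{equation}\label{eq:Oleinik}
\max\{w,0\}\le\tfrac32h(T)+C(G+\nu).
\end{equation}
Let $\rho_+'$ be the measure of the rarefactions after the regrouping, and let $I_i$ be disjoint intervals. At most two blocks have their new fronts only partly in $I_i$, and they add at most $2\sqrt\nu$ to $\rho_+'(I_i)$. Enclose the blocks whose new fronts all lie in $I_i$ in a strip $S_i$. These strips can be taken disjoint, with $h_i(T)\le\lambda|I_i|+o(1)$.

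Subdivide $S_i$ into one strip per block and add up~\eqref{eq:Oleinik}. There are $O(\nu^{-1/2})$ blocks, so the errors $C\nu$ add up to $o(1)$. Since $h$ and $G$ are additive,
\[
\rho_+'(I_i)\le\tfrac32\lambda|I_i|+CG_i+o(1).
\]
By~\eqref{eq:G} and Lemma~\ref{lem:hor}, $G_i\le C\sqrt\theta\,\lambda|I_i|+\rem_i\big(\sqrt\theta(\delta+P)\big)$. For small $\theta$, therefore,
\[
\rho_+'(I_i)\le2\lambda|I_i|+\rem_i\big(\sqrt\theta(\delta+P)\big).
\]
As $2\lambda_k=4\lambda_{k+1}$, rule~\eqref{eq:rule} gives $P'\le C\sqrt\theta(\delta+P)+o(1)$, and~\eqref{eq:P} follows.
\end{proof}

\subsection{The Global Solution}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\theta$ so that all the above holds.

\smallskip\noindent\textbf{1. Improved bounds.} Assume~\textbf{(H)} up to $\bar t$. The waves born at time $0$ have strength at most $C\nu\|f_o'\|_{L^\infty}$. By the choice of $T_0$ and~\eqref{eq:rule}, $P_0=o(1)$. Proposition~\ref{prop:window} gives, by induction,
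\begin{equation}\label{eq:all}
\delta_k+P_k\le\omega_k+o(1),\qquad Y_k+Z_k\le C\omega_k+o(1),
\end{equation}
and $\omega_k\le C\eps$ by~\eqref{eq:omega}. Set $\varsigma_y=0$ before the creation of the junction $y$. Lemma~\ref{lem:cubic} and~\eqref{eq:omega} yield
\begin{equation}\label{eq:s}
\sum_y\tv\big(\varsigma_y;[0,\bar t]\big)\le C\sum_kY_k^3+o(1)\le C[f_o]_3^3+o(1).
\end{equation}
By~\eqref{eq:Pi}, \eqref{eq:small} and~\eqref{eq:all},
\[
d_y\le C\sup_t|\varsigma_y|+\big(C\eps+o(1)\big)d_y+C\sum_nb_{y,n}.
\]
Absorbing the middle term and using Lemma~\ref{lem:cubic} again, we obtain
\begin{equation}\label{eq:d}
\sum_yd_y\le C\big(\tv(s_o)+[f_o]_3^3\big)+o(1).
\end{equation}

Now follow a $+$ path backward to time $0$. At a regrouping, restart it from the same point, or slightly to the left if a $+$ front was there. The path crosses each junction at most once, and is within $\nu^2$ of it at no more than one reset. This changes $z_+$ by at most $Cd_y$. By~\eqref{eq:W}, the $-$ fronts crossed in window $k$ change $z_+$ by at most $CY_k^3$. A regrouping changes it by $o(1)$. The same holds for $z_-$, so
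\begin{equation}\label{eq:z}
\|z_\pm(t)\|_{L^\infty}\le\|z_\pm(0)\|_{L^\infty}+C\big(\tv(s_o)+[f_o]_3^3\big)+o(1).
\end{equation}
At any time in window $k$, the jumps of $s$ at the fronts add up to at most $CY_k^3$. With~\eqref{eq:s},
\begin{equation}\label{eq:tvs}
\tv\big(s(t)-s(0)\big)\le C[f_o]_3^3+o(1).
\end{equation}
Moreover $s(t)=s(0)$ for large $|x|$. Thus all the quantities in~\textbf{(H)} are at most $C\eps+o(1)$.

\smallskip\noindent\textbf{2. Continuation.} The latter bound holds at time $0$. If it holds before an event, it holds just after it with a larger constant. Indeed, a collision involves strengths at most $Y$ and at most doubles $Y$. A reset multiplies each jump by at most $C$ and emits a mass at most $C\sum_yd_y$. A regrouping changes $U$ and $(j_y)_y$ by $o(1)$, does not raise $Y$ by more than $o(1)$, and satisfies~\eqref{eq:P}. If $\eps_o$ is small with respect to $\theta$, and $\nu$ is small, then~\textbf{(H)} holds after the event, and step~1 restores the original constant. By induction on the events, the algorithm is defined on all the chosen windows.

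\smallskip\noindent\textbf{3. Regular data.} By~\eqref{eq:Mstar} and~\eqref{eq:d}, the approximate solutions have uniformly bounded variation and are $L^1$ Lipschitz in time up to $o(1)$. Let $\nu\to0$. Helly's theorem and a diagonal argument in the number of windows give a global entropy solution. Items 1, 2, 5 and~6 follow from~\eqref{eq:z}, \eqref{eq:tvs}, \eqref{eq:Mstar}, \eqref{eq:d} and the bound $2\bar c$ on the speeds. For $t$ in window $k$, Lemma~\ref{lem:hor}, \eqref{eq:small} and~\eqref{eq:all} give
\[
\tv\big((p,u)(t);I\big)\le C\lambda_k|I|+C\omega_k .
\]
Since $t<2T_k$, item~3 follows.

The choice $\hat f=0$ is always admissible. It gives $\delta_j^3\le C\|f_o\|_{L^2}^2/T_j$, hence $\omega_k\le C\|f_o\|_{L^2}^{2/3}t^{-1/3}$. By~\eqref{eq:rel}, it also gives $\|(p-\bar p,u)(t)\|_{L^2}\le C\|f_o\|_{L^2}$. On any interval $I$, therefore,
\[
|(p-\bar p,u)(t)|\le C\big(|I|^{-1/2}\|f_o\|_{L^2}+|I|/t+\omega_k\big).
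\]
Taking $|I|=(t\|f_o\|_{L^2})^{2/3}$ proves item~4.

\smallskip\noindent\textbf{4. General data.} The cutoffs $\chi_n=\min\{1,(2-n^{-1}\log|x|)_+\}$ satisfy $[\chi_n]_3\to0$, and $[\chi_nf_o]_3\le[f_o]_3+\|f_o\|_{L^\infty}[\chi_n]_3$. Replace $f_o$ with $\chi_nf_o$, extend $s_o$ from $[-n,n]$ by its end values, and mollify. We obtain regular data that converge to $U_o$ in $L^1_{\rm loc}$. The constants in items 1--5 do not depend on these data.

By items 1--3 and~\eqref{eq:E}, the corresponding solutions are locally bounded in $BV$ and locally $L^1$ Lipschitz in time for $t>0$, uniformly in $n$. A subsequence converges in $L^1_{\rm loc}$ for every $t>0$. The limit satisfies~\eqref{eq:E}, $\partial_ts\ge0$ and items 1--5. Moreover $s(t)\ge s_o$, and the conserved variables $V=(v,u,e+u^2/2)$ converge weakly to $V_o$ as $t\to0$. By~\textbf{(E)}, $s$ is a uniformly concave function of $V$, so that
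\[
|V(t)-V_o|^2\le C\,Ds(V_o)\big(V(t)-V_o\big).
\]
Integration over bounded intervals shows that the datum is attained strongly.
\end{proof}

\end{document}
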